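# The extreme eigenvalues of Wigner matrices to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a complete asymptotic expansion for the joint distribution function of the largest and smallest eigenvalues of a real or complex Wigner matrix. The entries need only have finite moments and may be discrete. Every term is a polynomial differential operator applied to a product of two Tracy–Widom laws. It follows that the optimal rate of convergence to the Tracy–Widom law is exactly $N^{-2/3}$. The best previous bound was $N^{-1/3+o(1)}$. We also determine the asymptotic correlation of the two extreme eigenvalues.

## 1. Introduction

Let $\beta\in\{1,2\}$ and $\alpha=2/\beta$. A *Wigner matrix* $H$ is an $N\times N$ Hermitian matrix with independent entries on and above the diagonal, where $\sqrt N H_{ij}\sim\xi$ for $i<j$ and $\sqrt NH_{ii}\sim\zeta$. Both variables are centered with all moments finite, and $\mathbb E|\xi|^2=1$. If $\beta=1$, then $\xi$ is real. If $\beta=2$, then $\mathbb E\xi^2=0$. Put
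$$d=\mathbb E\zeta^2-\alpha,\qquad \gamma=\mathbb E\zeta^3,\qquad \kappa=\mathbb E|\xi|^4-1-\alpha .$$
These numbers vanish for the GOE and GUE, which we denote by $G$. Let $F=F_\beta$ be the Tracy–Widom distribution function [TW].

### Previous results

Convergence of $N^{2/3}(\lambda_{\max}-2)$ to $F$ was proved in [So, EYY]. Bourgade [Bo] obtained the rate $N^{-2/9+o(1)}$. The best known rate, $N^{-1/3+o(1)}$, is due to Schnelli and Xu [SX]. They remark that it may be optimal in general, and suspect that a better centering, where one exists, depends on the fourth moment.

More is known for invariant ensembles. Johnstone and Ma [JM] proved the rate $N^{-2/3}$ for the GUE and for the GOE with $N$ even. Bornemann [B2] showed that the first ten GUE corrections are polynomial differential operators applied to $F$, and derived GOE analogues under unproved hypotheses. Liu, Mao and Zhang [LMZ] proved that unitary ensembles have expansions to all orders.

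The two extreme GUE eigenvalues are asymptotically independent [BDN]. Bornemann [B1] found the first correction to this independence. He conjectured asymptotic independence for all Wigner matrices, and observed numerically a correlation $cN^{-2/3}$ with a non-universal constant $c$.

### New results

Define
$$\mu=d+\kappa+\frac{1-\alpha}2,\qquad \mathfrak a=\frac d2+\kappa-\frac{3\alpha}{40},\qquad \mathfrak b=\frac\alpha4+d-2\kappa,$$
$$S_+=N^{2/3}\Big(\lambda_{\max}-2-\frac\mu N\Big),\qquad S_-=N^{2/3}\Big(-\lambda_{\min}-2-\frac\mu N\Big).$$
Let $\mathbf F(s,t)=F(s)F(t)$. Let $\mathcal A$ be the unital algebra generated by the operators $s^k\partial_s$ and $t^k\partial_t$, $k\ge0$.

**Theorem 1.** There are $D_4,D_5,\ldots\in\mathcal A$, depending only on $\beta$ and the moments of $\xi,\zeta$, such that for every $n\ge4$, uniformly in $s,t\in\mathbb R$,
$$\mathbb P(S_+\le s,\ S_-\le t)=\mathbf F+\sum_{j=4}^{n-1}N^{-j/6}D_j\mathbf F+O(N^{-n/6}).$$
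The first two operators are
$$D_4=\frac{s^2\partial_s+t^2\partial_t}{20}+\mathfrak a(\partial_s^2+\partial_t^2)-\mathfrak b\,\partial_s\partial_t,\qquad D_5=-\gamma(\partial_s-\partial_t).$$

Unlike the classical Edgeworth expansion, this requires no Cramér condition. For the GOE it proves the first correction predicted in [B2]. For both Gaussian ensembles it proves the differential-operator form at every order.

**Corollary 2 (optimal rate).** Uniformly in $s$,
$$\mathbb P(S_+\le s)=F(s)+N^{-2/3}\Big(\frac{s^2}{20}F'(s)+\mathfrak aF''(s)\Big)-\gamma N^{-5/6}F'(s)+O(N^{-1}).$$
No affine normalization of $\lambda_{\max}$ has Kolmogorov distance $o(N^{-2/3})$ from $F$.

**Corollary 3 (correlation).** We have
$$\operatorname{Cov}(\lambda_{\max},\lambda_{\min})=\mathfrak bN^{-2}+O(N^{-7/3}).$$
Hence the correlation is $(\mathfrak b+o(1))N^{-2/3}/\sigma_\beta^2$, where $\sigma_\beta^2$ is the variance of $F$.

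For the GUE, $\mathfrak b=1/4$, as in [B1]. For the uniform ensemble simulated there, $d=-1/2$ and $\kappa=-3/5$, so $\mathfrak b=19/20$. The limiting ratio is $3.8$, where the finite-$N$ simulations suggested about $3$.

### Method

We differentiate the sharp indicator of the event that the spectrum lies in an interval. Section 3 shows, by induction on scales, that a tiny Gaussian component can be added and then removed by extrapolation. Section 4 proves sharp bounds on expected derivatives of the indicator. Section 5 uses them to expand around the Gaussian ensemble. Section 6 treats that ensemble through two exact partial differential equations.

## 2. Notation and standard inputs

Throughout,
$$x=2+sN^{-2/3},\qquad y=-2-tN^{-2/3},\qquad f(H)=\mathbf 1\{y<H<x\},\qquad h=N^{-1/3}.$$
A quantity is *negligible* if it is $O(N^{-A})$ for every $A$. "W.o.p." means outside an event of negligible probability. For deterministic functions of $(s,t)$, we write $A\prec B$ or $A=O_\prec(B)$ if for every $\varepsilon>0$ there is $\delta>0$ such that $|A|\le N^\varepsilon B$ for $|s|,|t|\le N^\delta$ and large $N$.

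We use the following results of [EYY, EKYY]; see also [SX, §2]. For fixed small $\varepsilon,\delta>0$, w.o.p.:

- **Rigidity.** The $j$th eigenvalue is within $N^{-2/3+\varepsilon}\min(j,N+1-j)^{-1/3}$ of its semicircle quantile.
- **Delocalization.** All unit eigenvectors satisfy $\|u\|_\infty^2\le N^{-1+\varepsilon}$.
- **Local law.** For $z=\pm2\pm iN^{-2/3+\delta}$, the resolvent $R(z)=(z-H)^{-1}$ satisfies $|R_{ab}(z)-\operatorname{sgn}(\operatorname{Re}z)\delta_{ab}|\le N^{-1/3+\delta/2+\varepsilon}$.

These statements are uniform given bounds on the moments, and remain true after deleting boundedly many rows and columns. We also use the standard large deviation bounds for linear and quadratic forms in independent variables, and the fact that $F'$ is a Schwartz function.

Define derivatives by $d\Phi=\sum_{a,b}dH_{ab}\,\partial_{ab}\Phi$, with $\partial_{ab}=\partial_{ba}$ in the real case. Thus
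$$\partial_{ab}H_{ij}=\alpha^{-1}\big(\delta_{ai}\delta_{bj}+(\alpha-1)\delta_{aj}\delta_{bi}\big).$$
A *graph* $\Gamma$ is a finite multiset of ordered pairs of indices, with loops allowed. Put $\partial_\Gamma=\prod_{ab\in\Gamma}\partial_{ab}$. Let $e(\Gamma)$ be the number of edges, $c(\Gamma)$ the number of components (ignoring orientation), and $o(\Gamma)$ the number of vertices of odd degree. Graphs have bounded size, and constants may depend on that size. When $H$ has a Gaussian component, $\mathbb E\,\partial_\Gamma f(H)$ is the pairing of the distribution $\partial_\Gamma f$ with the smooth density of $H$.

We use the cumulant expansion [KKP] in the form
$$\mathbb E[H_{ji}\Phi]=\frac\alpha N\mathbb E\,\partial_{ij}\Phi+\sum_{r\le r_0}\mathbb E\,\mathcal C^{(r)}_{ij}\Phi+\text{remainder}.\tag{2.1}$$
Here $\mathcal C_{ij}^{(r)}$ is $N^{-(r+1)/2}$ times a homogeneous polynomial of degree $r$ in $\partial_{ij},\partial_{ji}$ with bounded coefficients. The sum starts at $r=2$ if $i\ne j$ and at $r=1$ if $i=j$. The remainder is a Taylor remainder. It has a factor of size $N^{-(r_0+2)/2}$ and involves derivatives of order $r_0+1$, with the entry multiplied by a number in $[0,1]$.

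## 3. Smoothness in finitely many entries

In this section $\varepsilon=10^{-3}$, $|s|,|t|\lesssim N^\varepsilon$, $\rho=N^{-1-\varepsilon}$ and $L=N^{0.4}$. Call random variables *standard* if they satisfy the assumptions on $\xi$ with uniformly bounded moments.

Let $M$ be a Wigner matrix with boundedly many rows and columns deleted. Let $X$ be independent of $M$, with $K$ columns, such that $\sqrt NX$ has independent standard entries. Put
$$R_1=(x-M)^{-1},\qquad R_2=(y-M)^{-1},\qquad Q=(X^*R_1X,\ X^*R_2X),$$
$$\Omega(M)=\{y+\rho\le M\le x-\rho\},\qquad \mathfrak m(E)=\mathbb P(\Omega(M),\ Q\in E).$$
On $\Omega(M)$, rigidity gives $\operatorname{tr}|R_l|\lesssim N^{3\varepsilon}/\rho+N$. Together with delocalization this gives, w.o.p. on $\Omega(M)$,
$$|(R_l)_{jk}|\lesssim N^{5\varepsilon},\qquad \|R_le_k\|\lesssim N^{1/2+5\varepsilon},\qquad |Q|\lesssim N^{5\varepsilon}.\tag{3.1}$$

**Lemma 4.** For all fixed $K$ and $B$, the Fourier transform $\widehat{\mathfrak m}(\Theta)$ is negligible, uniformly for $L\le|\Theta|\le N^B$.

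We first record a consequence of this statement on a range $L\le|\Theta|\le T$, with $T$ a power of $N$. Let $D$ be the real dimension of the space containing $Q$. Take a Schwartz probability density $\phi$ with $\hat\phi$ supported in the unit ball, and a Schwartz function $k$ with $\hat k=1$ on that ball. Write $\phi_T=T^D\phi(T\cdot)$ and $k_L=L^Dk(L\cdot)$.

By Fourier inversion, $\mathfrak m*\phi_T$ and $\mathfrak m*\phi_T*k_L$ differ negligibly in the supremum norm. By (3.1), they also differ negligibly in $L^1$. Let $E^+$ denote the $N^\varepsilon/T$-neighborhood of $E$. Then
$$\mathfrak m(E)\lesssim\sup_z\int_{E^+}\frac{L^D\,dz'}{(1+L|z'-z|)^{D+1}}+\text{negligible}.\tag{3.2}$$

*Proof of Lemma 4.* **Decoupling.** We use the classical decoupling of quadratic forms, as in [V]. Write $\Theta=(\Theta^1,\Theta^2)$. Choose $a,b$ so that the numbers $\theta_l=\Theta^l_{ba}$ satisfy $\max_l|\theta_l|\gtrsim|\Theta|$. The two cases are symmetric, so assume $|\theta_1|\gtrsim|\Theta|$. Put $A=\theta_1R_1+\theta_2R_2$.

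Let $J$ be a uniformly random set of row indices. Condition on everything except the two groups $(X_{jb})_{j\in J}$ and $(X_{ka})_{k\notin J}$. The only part of the phase involving both groups is $2\operatorname{Re}\sum\bar X_{ka}A_{kj}X_{jb}$. Cauchy–Schwarz gives
$$|\widehat{\mathfrak m}(\Theta)|^2\le\mathbb E\Big[\mathbf 1_{\Omega(M)}\prod_{k\notin J}|\varphi_k(v_k)|\Big],\qquad v=N^{-1}AY.$$
Here $\varphi_k(v)=\mathbb E\exp(2i\sqrt N\operatorname{Re}\bar X_{ka}v)$ and $Y_j=\mathbf 1_{j\in J}\sqrt N(X_{jb}-\tilde X_{jb})$, with $\tilde X$ an independent copy of $X$. The $Y_j$ are again independent and standard.

Put $\|v\|_k=(1-|\varphi_k(v)|^2)^{1/2}$. This function is even and subadditive, and $\|v\|_k\ge c|v|$ for $|v|\le c$. It suffices to prove that, w.o.p. on $\Omega(M)$,
$$\sum_{k\notin J}\|v_k\|_k^2\gtrsim N^\varepsilon.\tag{3.3}$$

**The range $L\le|\Theta|\le N^{0.45}$.** By (3.1), $|v_k|\lesssim|\Theta|N^{-1/2+6\varepsilon}=o(1)$ w.o.p. So it suffices to bound $\sum_{k\notin J}|v_k|^2$ from below.

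Let the columns of $U$ be the $O(N^{1/4})$ eigenvectors of $M$ with $|\lambda|\ge2-N^{-1/2}$. Delocalization gives $\|U^*\mathbf 1_JU-\frac12\|\le\frac14$ w.o.p. On the orthogonal complement of these vectors, $A$ has norm $O(|\Theta|N^{1/2})$. On their span, rigidity shows that $A$ has at least $\lceil N^\varepsilon\rceil$ singular values $\gtrsim|\Theta|N^{2/3-\varepsilon}$. The same therefore holds for $\mathbf 1_{J^c}A\mathbf 1_J$.

Given $M$ and $J$, the projection of $Y$ onto the corresponding right singular vectors has norm at least $1$ w.o.p. Hence $\sum_{k\notin J}|v_k|^2\gtrsim|\Theta|^2N^{-2/3-2\varepsilon}$, which proves (3.3).

**Induction on scales.** Assume the lemma up to frequency $T\ge N^{0.45}$, for all choices of $K$, $M$ and $X$. We prove (3.3) for $T\le|\Theta|\le TN^{1/4}$. Finitely many such steps give the lemma.

Let $Z_k=\{v:\|v\|_k^2\le N^{-1+\varepsilon}\}$. Call $k$ *bad* if $k\notin J$ and $v_k\in Z_k$. Fix a set $I$ of $m$ indices and write
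$$M=\begin{pmatrix}M_I&Z^*\\ Z&M'\end{pmatrix}.$$
If all $k\in I$ are bad, then $Y=(0,Y')$. Let $R_l'$ be the resolvents of $M'$ at $z_1=x$ and $z_2=y$. The Schur complement formula gives
$$v_I=N^{-1/2}\sum_l\theta_lS_l^{-1}\ell_l,\qquad S_l=z_l-M_I-Z^*R'_lZ,\qquad \ell_l=N^{-1/2}Z^*R_l'Y'.\tag{3.4}$$
Given $M_I$, this is a function of the variable $Q'$ associated with $M'$ and $X'=(Z,N^{-1/2}Y')$. The induction hypothesis applies to $Q'$, and $\Omega(M)\subset\Omega(M')$ by interlacing.

On $\Omega(M)$ we have $S_l^{-1}=(R_l)_{II}$, and $R_l$ is definite with $|R_l|\ge1/5$. So w.o.p. on this event,
$$\|S_l\|\le5,\qquad \|S_l^{-1}\|\lesssim N^{5\varepsilon},\qquad |Q'|\lesssim N^{5\varepsilon}.$$
Let $E$ be the set of $Q'$ obeying these bounds for which (3.4) gives $v_k\in Z_k$ for all $k\in I$. On $E^+$ we have $\|S_l\|\le6$, and each $v_k$ is within $O(r)$ of $Z_k$, where
$$r=N^{-1/2+\varepsilon}+|\Theta|N^{-1/2+16\varepsilon}/T .$$
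By subadditivity, two points of $Z_k$ at distance at most $c$ are at distance $O(N^{-1/2+\varepsilon/2})$. So this neighborhood of $Z_k$ fills a fraction $O(r/\min(1,\sigma))$ of any ball of radius $\sigma$. For $\sigma=|\theta_1|N^{-1/2}/L$, that fraction is $O(N^{-\varepsilon})$.

In (3.2), substitute $\ell_1\mapsto\ell_1+S_1u$, where $|u_k|\le1/L$. This preserves Lebesgue measure and changes the kernel by a bounded factor. It shifts $v_I$ by $N^{-1/2}\theta_1u$. Averaging over $u$ gives
$$\mathbb P(\Omega(M),\text{ all }k\in I\text{ are bad})\lesssim N^{-\varepsilon m}.$$
Apply Markov's inequality to the number of bad $m$-sets. The probability of $\Omega(M)$ together with at least $N/4$ bad indices is $O(N^{-\varepsilon m})$. Since $m$ is arbitrary and $|J^c|\ge N/3$ w.o.p., (3.3) follows. ∎

**Proposition 5.** For fixed $B$ and $N^{-B}\le\tau\le N^{-1}$, and with $G$ independent of $H$,
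$$|\mathbb E\,\partial_\Gamma f(H+\sqrt\tau G)|\lesssim L^{e(\Gamma)}.$$

*Proof.* After division by $\sqrt{1+\tau}$, the matrix is a Wigner matrix. Choose $K$ indices, including the vertices of $\Gamma$, and write it as $\left(\begin{smallmatrix}V&X^*\\X&M\end{smallmatrix}\right)$. The event $f=1$ says that $y<M<x$ and that $Q$ lies in the convex set
$$C_V=\{Q_1<x-V,\ Q_2>y-V\}.$$
Suppose $f=1$ but $\Omega(M)$ fails. Then an extreme eigenvector $u$ of $M$ satisfies $|\langle u,X_a\rangle|^2\le5\rho$ for all $K$ columns $X_a$. By delocalization and the Berry–Esseen theorem, this has probability $O(N^{-\varepsilon K/2})$.

By Lemma 4 and (3.2), the $N^\varepsilon/T$-neighborhood of $\partial C_V$ has $\mathfrak m$-measure $O(N^{C_K}/T)$. Choose $K$ large and then $T$ large. For any prescribed $A$ we obtain, uniformly in $V$,
$$\mathbb E[f\mid V]=(\mathfrak m*\phi_T*k_L)(C_V)+O(N^{-A}).$$
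The sets $C_V$ are translates of one another, so derivatives of order $e$ of the first term are $O(L^e)$. Derivatives of order $e$ of the density of $V$ have $L^1$ norm $O((N/\tau)^{e/2})$. Taking $A$ large finishes the proof. ∎

Put $\tau_0=N^{-1.9}$ and $g(\tau)=\mathbb Ef(H+\sqrt\tau G)$. Differentiation in $\tau$ inserts $\frac\alpha{2N}\sum\partial_{ij}\partial_{ji}$. Hence $|g^{(m)}|\lesssim N^{1.8m}$ on $[N^{-B},N^{-1}]$. For $B\ge2$, Lagrange interpolation gives bounded weights $c_j$ with
$$g(N^{-B})=\sum_{j=1}^mc_j\,g(j\tau_0)+O(N^{-m/10}).\tag{3.5}$$

## 4. Sharp derivative bounds

Let $\mathsf E=e_1e_1^*$. Call $H$ *regular* if it has one of two forms.

1. $H=\sqrt{1-\tau}\,H'+\sqrt\tau\,G$, where $H'$ is an independent Wigner matrix and $\tau_0/2\le\tau\le1$.
2. $H=CGC+u\mathsf E$, where $C=\operatorname{diag}(c_0,1,\dots,1)$ and, for some $\theta_1,\theta_2\in[0,\frac34]$,
$$c_0^2=\frac{x-y}{x-y-\theta_1-\theta_2},\qquad u=x-c_0^2(x-\theta_1).$$

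The second form is needed in Section 6. For it,
$$z-H=C(z-G-\theta(z)\mathsf E)C,\tag{4.1}$$
where $\theta(z)$ is affine, $\theta(x)=\theta_1$ and $\theta(y)=-\theta_2$. In this case (2.1) has terms $r=1$ in the first row and column, and a term $r=0$ with coefficient $u$ at $(1,1)$.

**Proposition 6.** Uniformly over regular $H$, we have $\mathbb E\,\partial_\Gamma f(H)\prec N^{-c(\Gamma)/3}$.

*Proof.* Fix $0<\delta\le10^{-3}$, let $|s|,|t|\le N^\delta$, and put
$$\eta=N^{-2/3+\delta},\qquad\psi=N^{-1/3+\delta},\qquad\omega=(N\eta\psi)^2=N^{4\delta},\qquad\Lambda=N^{0.46}.$$
Note that $N\psi^3\ge1$. We prove $|\mathbb E\,\partial_\Gamma f|\lesssim\omega^{e(\Gamma)}\psi^{c(\Gamma)}$.

For $z=\pm2\pm i\eta$, w.o.p. all entries of $R(z)$ are within $\psi$ of those of a deterministic bounded real diagonal matrix depending only on $\operatorname{Re}z$. Its diagonal entries are $\operatorname{sgn}\operatorname{Re}z$, except possibly the first. This is the local law, combined in the second case with (4.1) and the rank-one resolvent formula. Let $\mathcal G$ be the set of matrices with this property. By the resolvent identity, $H$ stays in $\mathcal G$ w.o.p. when one entry is changed by at most $N^{-1/2+\delta}$. All pointwise bounds below are on $\mathcal G$.

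**Step 1: an identity.** Choose bounded constants $c_\pm$ so that
$$\chi(\lambda)=\sum_\pm \frac{c_\pm\eta^2}{(\lambda\mp2)^2+\eta^2}$$
equals $1$ at $x$ and $y$. Put $\Pi=\chi(H)$. At almost every boundary point of the convex set $\{y<H<x\}$, the normal is a multiple of $vv^*$, with $v$ an eigenvector for $x$ or $y$. Since $\Pi v=v$,
$$\partial_{ab}f=\sum_{i,j}W_{ij}\,\partial_{ij}f,\qquad W_{ij}=\Pi_{ia}\Pi_{bj}.\tag{4.2}$$

The derivative $\partial_\Sigma R_{ab}$ is a sum of products of resolvent entries along walks from $a$ to $b$ through all edges of $\Sigma$. If $c=c(\Sigma+ab)\ge2$, each product has at least $c$ off-diagonal factors. If $c=1$, the leading terms cancel in $R(z)-R(\bar z)$. Hence $|\partial_\Sigma\Pi_{ab}|\lesssim\eta\psi^{c(\Sigma+ab)}$. With $P$ the path $ia+ab+bj$, this gives
$$N^2|\partial_\Sigma W_{ij}|\lesssim\omega\,\psi^{c(\Sigma+P)-1}.\tag{4.3}$$

Define $\mathcal D_{\Gamma_1}=\sum_{i,j}\big(\frac N\alpha H_{ji}-\partial_{ij}\big)\partial_{\Gamma_1}W_{ij}$. We claim that
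$$|\partial_\Sigma \mathcal D_{\Gamma_1}|\lesssim\omega\,\psi^{c(\Sigma+\Gamma_1+ab)}.\tag{4.4}$$
The function $W_{ij}$ is a bounded combination of terms $\eta^2R_{ia}R'_{bj}$, where $R=R(z)$ and $R'=R(z')$. Let $m=N^{-1}\operatorname{tr}R$ and $m'=N^{-1}\operatorname{tr}R'$. Such a term contributes to $\alpha \mathcal D_\emptyset$ the $(b,a)$ entry of
$$N\eta^2\Big[\Big(\frac{z+z'}2-m-m'\Big)RR'-\frac{R+R'}2\Big]-(\alpha-1)\eta^2RR'(R+R').$$
With $c=c(\Sigma+ab)$, the same walk count gives
$$|\partial_\Sigma R_{ba}|\lesssim\psi^{c-1},\qquad|\partial_\Sigma(RR')_{ba}|\lesssim N\psi^{c+1},\qquad|\partial_\Sigma(R^2R')_{ba}|\lesssim N^2\psi^{c+2},$$
and $|\partial_\Sigma(z/2-m)|\lesssim\psi^{c(\Sigma)+1}$. This proves (4.4) for $\Gamma_1=\emptyset$. In general, $\mathcal D_{\Gamma_1}-\partial_{\Gamma_1}\mathcal D_\emptyset$ consists of terms $N\partial_{\Gamma_1-pq}W_{ij}$ with $pq\in\Gamma_1$ and $\{i,j\}=\{p,q\}$. By (4.3), they obey (4.4) with an extra factor $(N\psi^2)^{-1}$.

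**Step 2: a crude bound.** A *weight* is a smooth function whose derivatives are globally bounded by powers of $N$. Let $w$ be a weight with all derivatives $O(1)$ on $\mathcal G$. Write $H=H_0+\sqrt{\tau_0/2}\,G'$ with $G'$ an independent copy of $G$. We claim that
$$|\mathbb E[w\,\partial_\Gamma f\mid H_0]|\lesssim\Lambda^{e(\Gamma)}+N^C\,\mathbb P(H\notin\mathcal G\mid H_0)^{1/2}.\tag{4.5}$$
Let $e=e(\Gamma)$. Iterating (4.2) and using (4.3), we can write
$$w\,\partial_\Gamma f=\sum_{k\le e}\ \sum_{e_1,\dots,e_k}U_{e_1\dots e_k}\,\partial_{e_1}\cdots\partial_{e_k}f,\qquad|\partial_\Sigma U_{e_1\dots e_k}|\lesssim\omega^eN^{-2k},$$
where each $e_l$ runs over all pairs of indices.

Integrate by parts $k$ times in the standard Gaussian coordinates of $G'$. This produces a factor $O((N/\tau_0)^{k/2})$ and the $k$-fold Gaussian divergence of $U$. By Meyer's inequality [NP, §2.5], its $L^2$ norm is at most a constant times the sum of the $L^2$ Hilbert–Schmidt norms of the derivatives of $U$ of orders $j\le k$. On $\mathcal G$ these norms are $O(\omega^eN^{-k}(N\tau_0)^{j/2})$. The total is $O(\omega^e(N\tau_0)^{-k/2})$, which proves (4.5).

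Since $\Lambda\ll N^{1/2}$, the bound (4.5) justifies (2.1) for such distributions. Apply the expansion to the entries of $H_0$ after integrating out $G'$, and use exact integration by parts for $G'$. The remainder is smaller than any prescribed power of $N$ when $r_0$ is large. We omit these remainders from now on.

**Step 3: a recursion.** For $\Gamma\subset\Delta$, let $c_\Gamma(\Delta)$ count the components of $\Delta$ containing no edge of $\Gamma$. Call $(w,\Delta,\Gamma)$ *admissible* if $w$ is a weight and
$$|\partial_\Sigma w|\lesssim\psi^{c_\Gamma(\Delta+\Sigma)}\quad\text{for all }\Sigma.$$
Its *value* is $\psi^{-c(\Delta)}|\mathbb E\,w\,\partial_\Gamma f|$. We must bound the value of $(1,\Gamma,\Gamma)$. If $\Gamma=\emptyset$, the value of an admissible triple is $O(1)$.

Otherwise, pick $ab\in\Gamma$ and apply the remaining derivatives to (4.2). For each splitting $\Gamma=ab+\Gamma_1+\Gamma_2$, put $V_{ij}=\partial_{\Gamma_1}W_{ij}$ and $\Phi=\partial_{\Gamma_2}f$. By (2.1),
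$$\sum_{i,j}\mathbb E[wV_{ij}\partial_{ij}\Phi]=\mathbb E\Big[\Big(w\mathcal D_{\Gamma_1}-\sum_{i,j}V_{ij}\partial_{ij}w\Big)\Phi\Big]-\frac N\alpha\sum_{i,j,r}\mathbb E\,\mathcal C^{(r)}_{ij}(wV_{ij}\Phi).\tag{4.6}$$
We use the inequality
$$c_{\Gamma_2}(\Delta+\Sigma'+\Sigma'')\le c_\Gamma(\Delta+\Sigma')+c(\Sigma''+\Gamma_1+ab).\tag{4.7}$$
Indeed, a component counted on the left either contains a component of $\Sigma''+\Gamma_1+ab$, or is a component of $\Delta+\Sigma'$ with no edge of $\Gamma$.

*The first term of (4.6).* By (4.4) and (4.7), the triple $(\omega^{-1}w\mathcal D_{\Gamma_1},\Delta,\Gamma_2)$ is admissible. So is $(\omega^{-1}\sum V_{ij}\partial_{ij}w,\Delta,\Gamma_2)$. To see this, let $\nu\in\{0,1,2\}$ count how many of $i,j$ are vertices of $\Delta+\Sigma'+\Sigma''$. There are $O(N^{2-\nu})$ such pairs, and
$$|\partial_{\Sigma'}\partial_{ij}w|\lesssim\psi^{c_\Gamma(\Delta+\Sigma')+1-\nu},\qquad N^2|\partial_{\Sigma''}V_{ij}|\lesssim\omega\,\psi^{c(\Sigma''+\Gamma_1+ab)-1-\nu}.$$
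Now use (4.7) and $N\psi^2\ge1$.

*The second term of (4.6).* Split the $r$ derivatives as $E_1+E_2$, where $E_2$ acts on $\Phi$. Consider
$$w'=\omega^{-1}N^2\partial_{E_1}(wV_{ij}),\qquad\Delta'=\Delta+P+E_1+E_2,\qquad\Gamma'=\Gamma_2+E_2.$$
By (4.3) and the argument for (4.7), $\partial_\Sigma w'$ has a factor $\psi$ for every component of $\Delta'+\Sigma$ without an edge of $\Gamma'$, except possibly the component containing $P$. If $E_2\neq\emptyset$, that component contains an edge of $\Gamma'$, so $(w',\Delta',\Gamma')$ is admissible. If $E_2=\emptyset$, then $(\psi w',\Delta',\Gamma')$ is admissible.

If $\nu$ of the indices $i,j$ lie in $\Delta$, then $c(\Delta)-\nu\le c(\Delta')\le c(\Delta)$. In terms of values, the total coefficients are therefore as follows.

- For $r\ge2$ the total is $O(\omega N^{-(r-1)/2})$.
- The terms $r=1$ involve $O(N)$ pairs, of which $O(1)$ have $\nu=2$. Their total is $O(\omega N^{-1/2})$.
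- If $E_2=\emptyset$, these totals acquire a factor $\psi^{-1}$ and remain $O(\omega)$.
- The single term $r=0$ has coefficient $O(\omega/(N\psi^3))=O(\omega)$.

**Step 4: iteration.** Each application of Step 3 produces two kinds of terms. In the first, $e(\Gamma)$ decreases and the total coefficient is $O(\omega)$. In the second, $e(\Gamma)$ increases by at most $k$ and the total coefficient is $O(\omega N^{-k/2})$, for some $k\ge1$.

Up to constants, the coefficient times $\omega^{e(\Gamma)}$ never increases. So terms that reach $\Gamma=\emptyset$ contribute $O(\omega^{e})$, where $e$ is the initial number of edges. The coefficient times $\Lambda^{e(\Gamma)}$ gains a factor $N^{-0.03}$ at every step, while $c(\Delta)$ never increases. After boundedly many steps, (4.5) shows that the unfinished terms contribute $O(1)$. ∎

Let $\nabla=(\partial_{ji})_{i,j}$ and $T_k=\alpha^{k-1}N^{-k}\operatorname{tr}\nabla^k$. Each coincidence of summation indices gains a factor $N^{-1}$ and removes at most one component. Hence, for regular $H$,
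$$\mathbb E\,T_{k_1}\cdots T_{k_n}\partial_\Gamma f(H)\prec N^{-n/3}.\tag{4.8}$$

## 5. Expansion around the Gaussian ensemble

The next lemma plays the role of the unmatched-index estimates in [SX].

**Lemma 7.** For regular $H$ of the first form, $\mathbb E\,\partial_\Gamma f\prec N^{-c(\Gamma)/3-o(\Gamma)/4}$.

*Proof.* Conjugation invariance of $f$ gives
$$\sum_k(H_{bk}\partial_{vk}-H_{kv}\partial_{kb})f=0.$$
Let $v$ be a vertex of $\Gamma$ and $b$ an index outside $\Gamma$. After complex conjugation if necessary, $v$ has an outgoing edge $vq$. Replace it by $bq$ to obtain $\Gamma^*$. Apply $\partial_{\Gamma^*}$ to the identity and use (2.1). The Gaussian terms cancel, leaving
$$\mathbb E\,\partial_\Gamma f=\sum_{\Gamma'}\mathbb E\,\partial_{\Gamma'}f-\alpha\sum_{k,r}\mathbb E\big(\mathcal C^{(r)}_{kb}\partial_{vk}-\mathcal C^{(r)}_{vk}\partial_{kb}\big)\partial_{\Gamma^*}f.\tag{5.1}$$
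Here $\Gamma'$ is obtained from $\Gamma^*$ by moving one more half-edge from $v$ to $b$. If $\beta=2$, that half-edge must be incoming.

We prove the bound $N^{-c(\Gamma)/3-n/2}$ for all graphs with $o(\Gamma)\ge2n$. We use induction on $n$, and for fixed $n$ induction on the degree of a chosen odd vertex $v$. The case $n=0$ is Proposition 6.

Each $\Gamma'$ has the same odd vertices, at least as many components, and smaller degree at $v$. If $v$ has degree one, there is no $\Gamma'$. Every graph in the last sum has at least $2n-2$ odd vertices. If $k$ is a vertex of $\Gamma$ other than $v$, at most one component is lost and the coefficient is $O(N^{-3/2})$. For the remaining $k$, no component is lost and the total coefficient is $O(N^{-1/2})$. This closes the induction. ∎

Write $H\cdot\partial=\sum H_{ij}\partial_{ij}$. Let $\mathcal K_r$ be the part of degree $r$ of the formal series
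$$\log\mathbb Ee^{H\cdot\partial}-\log\mathbb Ee^{G\cdot\partial}.$$
It is $N^{-r/2}$ times a sum over $i\le j$ of polynomials in $\partial_{ij},\partial_{ji}$. The part $\mathcal K_2$ contains only diagonal terms. For a polynomial $P$ in the derivatives, write $\langle P\rangle=\mathbb E[Pf(G)]$. Put $p_N=\langle1\rangle$.

**Proposition 8.** Let $H$ be any Wigner matrix. For every $n$ and all sufficiently large $r_0$, with $\mathcal K=\sum_{r=2}^{r_0}\mathcal K_r$,
$$\mathbb Ef(H)=\sum_{k<n}\frac{\langle\mathcal K^k\rangle}{k!}+O_\prec(N^{-n/3}).$$

*Proof.* The matrix $H_u=uH+\sqrt{1-u^2}\,G$ is regular for $0\le u\le(1+\tau_0)^{-1/2}$. By the cumulant expansion, differentiating an expectation in $u$ inserts $\sum_rru^{r-1}\mathcal K_r$. Integrate from $0$ and iterate $n$ times. We obtain the asserted expansion for $H_u$, with $\mathcal K_r$ replaced by $u^r\mathcal K_r$. The error is controlled by terms $\mathbb E\,\mathcal K_{r_1}\cdots\mathcal K_{r_n}f(H_{u'})$ with $u'\le u$.

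Consider the part of such a term with $n_3$ off-diagonal cubic factors and $\nu$ coincidences among the summation indices. Its total coefficient is $O(N^{n_3/2-\nu})$. Its graphs satisfy $c\ge n-\nu$ and $o\ge2n_3-2\nu$. By Lemma 7 it is
$$O_\prec(N^{-n/3-\nu/6}).\tag{5.2}$$

Rescaling, we get $g(\tau)=\tilde g(\tau)+O_\prec(N^{-n/3})$ for $\tau=\tau_0,\dots,m\tau_0$, where
$$\tilde g(\tau)=\sum_{k<n}\frac1{k!}\mathbb E(\mathcal K^kf)(\sqrt{1+\tau}\,G).$$
By (4.8), $\tilde g^{(m)}\prec N^{C_n+2m/3}$. So for large $m$ both $g$ and $\tilde g$ satisfy (3.5) to the required accuracy. The comparison therefore holds at $\tau=N^{-B}$.

Since $\|G\|\le3$ w.o.p., $\mathbb Ef(H)$ lies, up to a negligible error, between the values of $g(N^{-B})$ with the endpoints moved by $3N^{-B/2}$. The function $\tilde g$ is Lipschitz in $(\tau,x,y)$ with constant $N^{C_n}$. Take $B$ large. ∎

Put $\partial_\pm=\partial_s\pm\partial_t$.

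**Proposition 9.** Each $\langle\mathcal K^k\rangle$ is a finite combination of terms $Dp_N$ with $D\in\mathcal A$ and coefficients rational in $N^{1/6}$. Moreover,
$$\mathbb Ef(H)=\Big[1-(d+\kappa)h\partial_++h^2\Big(\frac d2\partial_-^2+\kappa\partial_+^2+\frac{(d+\kappa)^2}2\partial_+^2\Big)-\gamma N^{-5/6}\partial_-\Big]p_N+O_\prec(N^{-1}).\tag{5.3}$$

*Proof.* **Structure.** We use the boundary operators $B_m=x^m\partial_x+y^m\partial_y$ of [ASvM]. The description of the normal in (4.2) gives $\operatorname{tr}(G^m\nabla)f=-B_mf$. Hence
$$-B_m\langle P\rangle=\mathbb E[P\operatorname{tr}(G^m\nabla)f].\tag{5.4}$$
Apply Leibniz's rule and Gaussian integration by parts. Each factor $G$ is replaced by $\alpha\nabla/N$, paired with another factor, or differentiated by $P$. Replacing all factors gives $N\langle PT_{m+1}\rangle$. If $P$ is a product of traces, all other terms are products of traces of lower degree.

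By induction on the degree, $\langle T_{k_1}\cdots T_{k_n}\rangle$ is a polynomial in the $B_m$ applied to $p_N$, with coefficients rational in $N$. A general $\partial_\Gamma$ may be replaced by its average under conjugation. By the Weingarten formula [CS], this average is a polynomial in traces with coefficients rational in $N$. The number of placements of each graph in $\mathcal K^k$ is a polynomial in $N$. This proves the first assertion.

**The action of $T_1,\dots,T_4$.** For homogeneous $P$, the cases $m=0,1$ of (5.4) read
$$-B_0\langle P\rangle=N\langle T_1P\rangle,\qquad-(B_1+\deg P)\langle P\rangle=N\langle T_2P\rangle.\tag{5.5}$$
Since $x-y$ is close to $4$, (4.8) shows that all $(s,t)$-derivatives of every $\langle\partial_\Gamma\rangle$ are $\prec1$.

Suppose the coefficients of $P$ have bounded absolute sum. Consider terms of (5.4) in which $P$ differentiates a factor $G$. Explore the path of $m$ factors starting from that one, whose indices are fixed by $P$. Every new free index comes with a replacement or a pairing, and hence with a factor $N^{-1}$. These terms therefore have total coefficient $O(1)$.

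Evaluating the pairings for $m=0,1,2,3$, we find that $-N^{-1}B_m\langle P\rangle$ equals, respectively,
$$\langle PT_1\rangle,\qquad\langle PT_2\rangle,\qquad\langle P(T_3+T_1)\rangle,\qquad\langle P(T_4+2T_2)\rangle.$$
The errors and all their $(s,t)$-derivatives are $O_\prec(N^{-1})$. To this accuracy,
$$T_k\ \text{ acts as }\ -kh\big(\partial_s+(-1)^k\partial_t\big),\qquad 1\le k\le4.\tag{5.6}$$

**The first terms.** For $G$, the last sum in (5.1) vanishes. So $\langle\partial_\Gamma\rangle$ is a sum over all ways to pair the half-edges at each vertex, matching incoming with outgoing ones if $\beta=2$. Each pairing gives a union of disjoint cycles. Graphs with an odd vertex contribute zero. A cycle of length $k$ can be replaced by $\alpha^{1-k}T_k$ with error $O_\prec(N^{-1})$.

Only three parts of $\mathcal K$ matter to this accuracy.

- The diagonal variance contributes $\frac d2\langle\partial_{11}^2\rangle$, which becomes $\frac d2\langle T_2+T_1^2\rangle$.
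- The diagonal third moment contributes $\frac\gamma6N^{-1/2}\langle\partial_{11}^3\rangle$, which becomes $\frac\gamma3N^{-1/2}\langle T_3\rangle$.
- The fourth cumulant contributes $\frac\kappa3\langle\partial_{12}^4\rangle$ if $\beta=1$ and $\frac\kappa8\langle\partial_{12}^2\partial_{21}^2\rangle$ if $\beta=2$. The pairings give six 4-cycles and three pairs of 2-cycles in the first case, and two of each in the second. Both become $\frac\kappa4\langle T_4+T_2^2\rangle$.

In $\langle\mathcal K^2\rangle$, an off-diagonal cubic factor survives only if the other factor uses the same pair of indices. Such terms are $O_\prec(N^{-1})$ by (5.2). By Proposition 6, so are the other overlapping terms, the terms with at least three cycles, and the terms carrying an extra factor $N^{-1/2}$. Thus
$$\langle\mathcal K^2\rangle=\Big\langle\Big(\frac d2T_2+\frac\kappa4T_4\Big)^2\Big\rangle+O_\prec(N^{-1}).$$
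Proposition 8 with $n=3$ and (5.6) now give (5.3). ∎

## 6. The Gaussian ensembles

**Proposition 10.** There are $A_j\in\mathcal A$ such that $p_N=\sum_{j<n}h^jA_j\mathbf F+O_\prec(h^n)$ for every $n$. The expansion may be differentiated any number of times in $s,t$. The first operators are $A_0=1$, $A_1=\frac{\alpha-1}2\partial_+$ and
$$A_2=\frac{A_1^2}2+\frac{s^2\partial_s+t^2\partial_t}{20}-\frac{3\alpha}{40}(\partial_s^2+\partial_t^2)-\frac\alpha4\partial_s\partial_t .$$

*Proof.* Write $(x_1,x_2)=(x,-y)$ and $(s_1,s_2)=(s,t)$. For $\theta\in[0,\frac34]^2$, define
$$q(x_1,x_2,\theta)=\mathbb P(G+\theta_1\mathsf E<x_1,\ -G+\theta_2\mathsf E<x_2).$$
Subscripts on $q$ denote derivatives in $\theta$.

**Step 1: all derivatives of $q$ in $(s_1,s_2,\theta)$ are $\prec1$.** By (4.1), $q=\mathbb Ef(H)$ for a regular $H$ of the second form. View this expectation as a function of independent variables $x,y,c_0,u$.

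Derivatives in $u$ and $c_0$ insert bounded smooth multiples of $\partial_{11}$, $N^{-1}\partial_{11}^2$ and $N^{-1}\sum_k\partial_{1k}\partial_{k1}$. As in (5.5), $B_0$ and $B_1$ insert $-NT_1$ and $-NT_2$, up to constants and operators of those types. The claim follows from (4.8).

**Step 2: two exact equations.** For $\{l,l'\}=\{1,2\}$,
$$\partial_{x_l}q+N(1-x_l\theta_l+\theta_l^2)\,q_l+\alpha\theta_l\,q_{ll}+\alpha c_l\,q_{12}=0,\qquad c_l=\theta_{l'}-\frac{(\theta_1+\theta_2)^2}{x_1+x_2}.\tag{6.1}$$
These are finite-$N$, two-edge analogues of the equation of Bloemendal and Virág [BV].

To prove them, let $\Psi(U,V)=\mathbb P(V<G<U)$ for Hermitian $U>V$. This function is smooth, as one sees by mapping the matrix interval to $\{0<Z<1\}$ by a translation and a congruence. Let $\mathsf A,\mathsf B$ be the matrices $\nabla$ in the variables $U,V$. In the following identities, coefficients stand to the left of derivatives.

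The distribution $\mathbf 1_{U>0}\mathbf 1_{V<0}$ is annihilated by $U\mathsf A$ and $\mathsf BV$, and hence by $\mathsf B(U-V)\mathsf A$. Shift both variables by $G$ and integrate by parts. Together with conjugation invariance, this gives
$$\Big(U+\frac\alpha N(\mathsf A+\mathsf B)\Big)\mathsf A\Psi=0,\qquad\mathsf B(U-V)\mathsf A\Psi=0,\qquad([U,\mathsf A]+[V,\mathsf B])\Psi=0.$$
Take the $(1,1)$ entries of the first two identities. Apply $\mathsf A_{k1}$ to the $(1,k)$ entry of the third and sum over $k>1$. Evaluate at $U=x_1-\theta_1\mathsf E$ and $V=-x_2+\theta_2\mathsf E$. With $a=\sum_{k>1}\mathsf A_{1k}\mathsf A_{k1}\Psi$ and $b=\sum_{k>1}\mathsf B_{1k}\mathsf A_{k1}\Psi$, we obtain
$$N(x_1-\theta_1)q_1=\alpha(q_{11}-q_{12}+a+b),$$
$$(x_1+x_2)\,b=(x_1+x_2-\theta_1-\theta_2)\,q_{12},$$
$$\partial_{x_1}q+Nq_1=\alpha(\theta_1a-\theta_2b).$$
Eliminating $a$ and $b$ gives (6.1) for $l=1$. The case $l=2$ follows from $G\mapsto-G$.

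**Step 3: a recursion in $N$.** Solve (6.1) for its second term and write the result as $q_l=\mathcal M_lq$. Integrating from $\theta=0$ gives $q=p_N+\mathcal Tq$, where
$$(\mathcal Tv)(\theta)=\int_0^1\sum_l\theta_l(\mathcal M_lv)(r\theta)\,dr.$$
Since $1-x_l\theta_l+\theta_l^2$ is bounded below, Step 1 gives
$$q=\sum_{k<n}\mathcal T^kp_N+O_\prec(h^n).$$
Here $\mathcal T^kp_N$ is $N^{-k}$ times a combination of $x$-derivatives of $p_N$ of order at most $k$. The coefficients are analytic and independent of $N$. By induction, a coefficient depends on $(x_l,\theta_l)$ only if its term contains $\partial_{x_l}$.

Add a row and a column to $G$, keeping the entry variances. The result is $\sqrt{1+1/N}$ times the Gaussian matrix of size $N+1$. Let $a_0\sim\mathcal N(0,\alpha/N)$ be the new diagonal entry. Let $b_0\sim\chi^2_{\beta N}/(\beta N)$ be the squared norm of the rest of the new column. Schur complements and rotation invariance give, up to a negligible error,
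$$p_{N+1}(s_1',s_2')=\mathbb E\,q\Big(x_1,x_2,\frac{b_0}{x_1-a_0},\frac{b_0}{x_2+a_0}\Big),\tag{6.2}$$
where $x_l=\sqrt{1+1/N}\,\big(2+s_l'(N+1)^{-2/3}\big)$.

Both $\theta$-arguments are close to $\frac12$ w.o.p., and the moments of $a_0,b_0$ are polynomials in $1/N$. Taylor expansion therefore gives operators $E_j\in\mathcal A$ with
$$p_{N+1}=p_N+\sum_{1\le j<n}h^jE_jp_N+O_\prec(h^n).\tag{6.3}$$
All derivatives of all terms are $\prec1$, and $n$ is arbitrary. By interpolation, (6.3) may be differentiated.

**Step 4: the first five operators.** Put $w_l=\theta_l/(1-\theta_l)$ and $r_l=s_l-hw_l$, and write $q=Q(r,w)$. By (6.1), $\partial_{w_l}Q\prec h^3$ with all derivatives. The equation becomes
$$\begin{aligned}\big(1-h^2s_lw_l(1+w_l)\big)\partial_{w_l}Q={}&\big[-h^3s_lw_l(1+w_l)+2\alpha h^4w_l(1+w_l)^2\big]\partial_{r_l}Q\\&-\alpha h^5\big[w_l(1+w_l)^3\partial_{r_l}^2+c_l(1+w_1)^2(1+w_2)^2\partial_{r_1}\partial_{r_2}\big]Q+O_\prec(h^6).\end{aligned}$$
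Substitute $s_l=r_l+hw_l$ and integrate from $w=0$. Up to $O_\prec(h^6)$,
$$Q=\Big[1+\sum_l\Big(\big(-h^3r_lI_1+h^4I_2-h^5r_l^2I_3\big)\partial_{r_l}-\alpha h^5I_4\partial_{r_l}^2\Big)-\alpha h^5I_5\partial_{r_1}\partial_{r_2}\Big]p_N(r).$$
Here $I_1,\dots,I_4$ are evaluated at $w_l$, and $I_5=I_5(w_1,w_2)$ is smooth. All vanish at the origin, and they satisfy:

| Function | Derivative in $w$ | Value at $w=1$ |
|---|---|---|
| $I_1$ | $w(1+w)$ | $5/6$ |
| $I_2$ | $2\alpha w(1+w)^2-w^2(1+w)$ | $17\alpha/6-7/12$ |
| $I_3$ | $w^2(1+w)^2$ | $31/30$ |
| $I_4$ | $w(1+w)^3$ | $49/20$ |
| $I_5(w,w)$ | $2w(1+w)^2$ | $17/6$ |

In (6.2) we have $w_l=b_0/(x_l\mp a_0-b_0)$. Therefore
$$\mathbb Ew_l=1-s_lh^2+3\alpha h^3+s_l^2h^4+O_\prec(h^5),\qquad s_l=s_l'+h-\frac{s_l'h^3}6-\frac{h^4}4+O_\prec(h^6).$$
The leading fluctuation of $w_l$ is $2(b_0-1)\pm a_0$. So, up to $O_\prec(h^6)$,
$$\mathbb Er_l-s_l'=\tfrac56s_l'h^3+(\tfrac34-3\alpha)h^4-s_l'^2h^5,\qquad\operatorname{Var}r_l=5\alpha h^5,\qquad\operatorname{Cov}(r_1,r_2)=3\alpha h^5.$$
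Also $\mathbb EI_1(w_l)=\frac56-2s_l'h^2+O_\prec(h^3)$. Inserting these values into (6.2) gives $E_1=E_2=E_3=0$ and
$$E_4=\frac{1-\alpha}6\partial_+,\qquad E_5=-\frac{s^2\partial_s+t^2\partial_t}{30}+\frac\alpha{20}(\partial_s^2+\partial_t^2)+\frac\alpha6\partial_s\partial_t.$$

**Step 5: $p_N\to\mathbf F$.** For $\beta=2$ this is [BDN]. The following argument covers both cases. Use the tridiagonal model of $\sqrt NG$, with independent diagonal entries $a_k\sim\mathcal N(0,\alpha)$ and off-diagonal entries $b_k\sim\chi_{\beta(N-k)}/\sqrt\beta$. Its negative is conjugate to the matrix with entries $-a_k$ and $b_k$.

The potentials $N^{-1/6}\sum_{k\le uN^{1/3}}(2\sqrt N-2b_k\mp a_k)$ converge jointly to $u^2/2+2\beta^{-1/2}\mathsf b_\pm(u)$. The Brownian motions $\mathsf b_\pm$ are independent, because $4\operatorname{Var}b_k-\operatorname{Var}a_k\to0$ on this range.

Take any joint subsequential limit of these potentials with $N^{2/3}(2-\lambda_{\max})$ and $N^{2/3}(2+\lambda_{\min})$. Test the quadratic forms on smooth compactly supported functions. This shows that each limiting eigenvalue is almost surely at most the variational ground state energy of the stochastic Airy operator driven by the corresponding $\mathsf b_\pm$. By [RRV, Theorem 1.1 and §2], the two have the same law. So they are equal almost surely, and the two limiting eigenvalues are independent.

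**Step 6: summation.** Since $E_1=E_2=E_3=0$, the increments in (6.3) and all their derivatives are summable. Thus
$$p_N=\mathbf F-\sum_{m\ge N}\ \sum_{4\le j<n}m^{-j/3}E_jp_m+O_\prec(h^{n-3}).$$
Suppose $p_m$ has an expansion with error $O_\prec(m^{-k/3})$, with all derivatives. For $k=0$ this is Step 1. Inserting the expansion and using the Euler–Maclaurin formula improves the error to $O_\prec(h^{k+1})$. This gives all orders, with
$$A_1=-3E_4,\qquad A_2=-\tfrac32(E_5+E_4A_1).$$
These are the stated operators. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Propositions 8, 9 and 10 give an expansion of $\mathbb Ef(H)$ in integer powers of $N^{-1/6}$, to any order. Its coefficients lie in $\mathcal A\mathbf F$, and its remainder is of type $O_\prec$. Replace $(s,t)$ by $(s+\mu h,t+\mu h)$ and expand again. This preserves the form of the coefficients.

Formula (5.3) and the values of $A_1,A_2$ identify all terms larger than $N^{-1}$. In particular, no positive power of $N$ occurs. The shift cancels the term of order $h$ and the associated multiple of $h^2\partial_+^2$. At order $h^2$, what remains is
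$$\frac d2\partial_-^2+\kappa\partial_+^2+A_2-\frac{A_1^2}2=D_4.$$
At order $N^{-5/6}$, what remains is $D_5$.

Because $F'$ is a Schwartz function, every element of $\mathcal A\mathbf F$ is bounded. Expanding one order further turns the remainder into $O(N^{-n/6})$ on a square $|s|,|t|\le N^\delta$.

Outside that square, move $(s,t)$ to its nearest point. The probability changes negligibly by rigidity, and each coefficient changes negligibly by the definition of $\mathcal A$. Finally, continuity of the coefficients allows strict inequalities to be replaced by weak ones. ∎

*Proof of Corollary 2.* Letting $t\to\infty$ gives the expansion. Suppose that, along a subsequence,
$$\mathbb P(S_+\le s+u_N+v_Ns)=F(s)+o(N^{-2/3})$$
uniformly in $s$. Then $u_N,v_N\to0$. Linearize and divide by $|u_N|+|v_N|+N^{-2/3}$. In the limit we get a nontrivial linear relation among $F'$, $sF'$ and $s^2F'/20+\mathfrak aF''$. Hence
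$$\mathfrak aF''=-(s^2/20+c_1s+c_2)F'$$
for some constants $c_1,c_2$. So $F'$ is either zero or a multiple of the exponential of a cubic polynomial. Neither is a probability density. ∎

*Proof of Corollary 3.* By Theorem 1,
$$\mathbb P(S_+\le s,S_-\le t)-\mathbb P(S_+\le s)\,\mathbb P(S_-\le t)=-\mathfrak bN^{-2/3}F'(s)F'(t)+\sum_{j=6}^{n-1}N^{-j/6}\phi_j(s,t)+O(N^{-n/6}).$$
Each $\phi_j$ is a sum of products of functions from $\mathbb RF+\mathcal S(\mathbb R)$, and it vanishes when $s$ or $t$ tends to $+\infty$. It is therefore a Schwartz function.

By Hoeffding's identity, the integral of the left side is $\operatorname{Cov}(S_+,S_-)$. Rigidity and the moment assumptions make the region outside $|s|,|t|\le N^\delta$ negligible. Taking $n$ large gives
$$\operatorname{Cov}(S_+,S_-)=-\mathfrak bN^{-2/3}+O(N^{-1}).$$
The same truncation gives $\operatorname{Var}S_\pm\to\sigma_\beta^2$. The corollary follows because $\operatorname{Cov}(\lambda_{\max},\lambda_{\min})=-N^{-4/3}\operatorname{Cov}(S_+,S_-)$. ∎
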